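\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{\bf Integrality Gaps Beyond $\sqrt{\log n}$ for\\ Small Set Expansion and Unique Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Semidefinite programming approximates Sparsest Cut within $O(\sqrt{\log n})$. When the pieces must have size $n/k$, as
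in Small-Set Expansion and min-max partitioning, the guarantee becomes $O(\sqrt{\log n\log k})$, and the same bound
holds for Unique Games with $k$ labels. We show that the two factors do multiply. Throughout the range
$(\log n)^{\Omega(1)}\le\log k\le(\log n)^{1/3}$, the relaxations with all triangle inequalities have integrality gap
$(\log n\log k)^{1/2-\eps}$. This nearly matches the algorithms of Bansal et al.\ and of Chlamtac, Makarychev and
Makarychev, and gives a gap of $(\log n)^{2/3-\eps}$ for both problems.

The main ingredient is a lattice of dimension at most $\ell^3$ with $2^\ell$ designated short vectors, in which every
moderately short vector is a sum of few designated ones. It also yields a replacement for the noisy hypercube that has
$k$ eigenvalues at least $1-(\log k)^{\eps-1}$ and only $2^{\log^3k}$ vertices.
\end{abstract}

\section{Introduction}

This paper concerns the limits of semidefinite programming for cutting small pieces out of a graph. The model problem is
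Small-Set Expansion (SSE)~\cite{RS10}. We are given a set $V$ of $n$ vertices, edge weights $w\ge0$ and a parameter
$\rho$, and we seek a nonempty set $S$ of at most $\rho n$ vertices that minimizes $\delta(S)/|S|$. Here $\delta(S)$ is
the weight of the edges leaving $S$.

For constant $\rho$, Arora, Rao and Vazirani~\cite{ARV} achieve ratio $O(\sqrt{\log n})$. Bansal, Feige, Krauthgamer,
Makarychev, Nagarajan, Naor and Schwartz~\cite{BFK} set out to extend that bound to small $\rho$, because SSE with
$\rho=1/k$ is the core of min-max $k$-partitioning. They obtained the bicriteria ratio $O(\sqrt{\log n\log(1/\rho)})$ by
rounding the following relaxation:
\begin{equation}\label{eq:sdp}
\begin{aligned}
\mathrm{SDP}_\rho=\min\quad&\sum_{\{u,v\}}w(u,v)\|\bar u-\bar v\|^2\Big/\sum_v\|\bar v\|^2\\
\text{s.t.}\quad&\{\bar v\}_{v\in V}\cup\{0\}\text{ satisfies the $\ell_2^2$ triangle inequalities},\\
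&\sum_v\ip{\bar u}{\bar v}\le\rho n\|\bar u\|^2\qquad\text{for all }u\in V.
\end{aligned}
\end{equation}
They propose two spreading constraints. The one displayed implies the other, so a lower bound for \eqref{eq:sdp} covers
both. The product $\sqrt{\log n\log k}$ had appeared earlier for Unique Games~\cite{CMM} and for min-sum
$k$-partitioning~\cite{KNS}.

Each parameter is known to matter on its own. Khot and Vishnoi~\cite{KV} proved a gap of $\Omega(\log k)$ for Unique
Games with $k=\Theta(\log n)$. The short code of Barak et al.~\cite{BGH} raised gaps of this kind to
$\exp((\log\log n)^{\Omega(1)})$. The relaxation of~\cite{KNS}, whose spreading constraints are weaker than those of
\eqref{eq:sdp}, has gap $\Omega(\log k)$. As for $n$, Naor and Young~\cite{NY} proved a gap of $\Omega(\sqrt{\log n})$
for Sparsest Cut with general demands, and a recent preprint of OpenAI~\cite{OAI} proves
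$\Omega(\sqrt{\log n}/(\log\log n)^3)$ for uniform demands. All of these results are consistent with \eqref{eq:sdp} and
the Unique Games relaxation having gap $O(\sqrt{\log n})$ for every $\rho$ and $k$. We show that this is false by a power
of $\log n$.

\subsection{Main Results}

\begin{theorem}\label{thm:sse}
Fix $\gamma\in(0,\frac13]$ and $\eps>0$. For infinitely many $n$ there are an $n$-vertex weighted graph and a parameter
$\rho$, with $(\log n)^{\gamma-\eps}\le\log(1/\rho)\le(\log n)^{\gamma+\eps}$, such that every nonempty set $S$ of at most
$\rho^{\eps}n$ vertices has $\delta(S)>0$ and
\[
\frac{\delta(S)}{|S|}\ \ge\ \big(\log n\,\log(1/\rho)\big)^{1/2-\eps}\cdot\mathrm{SDP}_\rho .
\]
\end{theorem}

So in this range no rounding of \eqref{eq:sdp} improves on~\cite{BFK} by a power of $\log n$, even if it may return a set
of size $\rho^\eps n$ in place of $\rho n$. At $\gamma=\frac13$ the exponent of $\log n$ in the gap approaches
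$\frac23$.

In Unique Games, each edge $uv$ carries a permutation $\pi_{uv}$ of $k$ labels. The goal is to label the vertices so as
to minimize the weight of the edges whose permutation is violated. The relaxation of~\cite{CMM} assigns orthogonal
vectors $\bar u_1,\dots,\bar u_k$ to each vertex $u$, with $\sum_i\|\bar u_i\|^2=1$. It imposes the triangle inequalities
on all vectors and the origin, and minimizes $\frac12\sum_{uv}w(u,v)\sum_i\|\bar u_i-\bar v_{\pi_{uv}(i)}\|^2$. Its gap
is $O(\sqrt{\log n\log k})$~\cite{CMM}.

\begin{theorem}\label{thm:ug}
Fix $\gamma\in(0,\frac13]$ and $\eps>0$. For infinitely many $n$ there is a unique game with $n$ vertices and $k$ labels,
with $(\log n)^{\gamma-\eps}\le\log k\le(\log n)^{\gamma+\eps}$, on which this relaxation has integrality gap at least
$(\log n\log k)^{1/2-\eps}$.
\end{theorem}

Both theorems are unconditional, and both concern these particular relaxations. We do not prove hardness of
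approximation, and we do not determine the gap for $\gamma>\frac13$.

\subsection{Additional Results and Extensions}

\paragraph{Balanced partitioning.} Our solution of \eqref{eq:sdp} consists of unit vectors, so it is also a fractional
$k$-partition.

\begin{corollary}\label{cor:part}
Let $k=1/\rho$. The graph of Theorem~\ref{thm:sse} admits unit vectors that satisfy the triangle inequalities, and
$\sum_{v\in S}\frac12\|\bar u-\bar v\|^2\ge|S|-n/k$ for all $u$ and $S$, and whose cost
$C=\sum w(u,v)\|\bar u-\bar v\|^2$ has the following property. Every partition into $k$ parts of size at most
$k^{-\eps}n$ satisfies
\[
k\max_i\delta(S_i)\ \ge\ \sum_i\delta(S_i)\ \ge\ (\log n\log k)^{1/2-\eps}\,C.
\]
\end{corollary}

\paragraph{A shorter short code.} The noisy hypercube on $2^k$ vertices has $k$ eigenvalues close to $1$, although its
small sets expand. We obtain such a graph with far fewer vertices.

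\begin{theorem}\label{thm:code}
For every $\eps>0$ and infinitely many $k$ there is a weighted Cayley graph on at most $2^{(\log_2k)^3}$ vertices with
the following properties. Its random walk has $k$ eigenvalues at least $1-(\log_2k)^{\eps-1}$, and every nonempty set
containing at most a $k^{-\eps}$ fraction of the vertices has conductance $1-o(1)$.
\end{theorem}

For these parameters the construction of~\cite{BGH} has $\exp((\log k)^{\Theta(\log\log k)})$ vertices. By Arora, Barak
and Steurer~\cite{ABS}, the exponent $3$ cannot be replaced by a constant below $2$.

\subsection{Techniques}

The two factors in the gap have different sources. The factor $\sqrt{\log n}$ in~\cite{OAI} comes from a continuous space
whose dimension is about $\log n$. The factor $\sqrt{\log k}$ comes from a space with $k$ orthogonal, slowly varying
functions and no small set of low expansion. We need one space with both features. A sphere of dimension $\log n$ has too
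few slowly varying functions, and the hypercube and the short code are far too large.

We use a flat torus. Its slowly varying functions correspond to the short vectors of a lattice, so we need a lattice with
very many short vectors and little additive structure among them. A designated vector of our lattice records the values
of a message $x\in\F^\ell$ under about $\ell$ small linear maps, called views. A general lattice vector is an integer
table on each view. We prove that tables of small total weight always come from a few messages. Consistent integer tables
go back to the super-assignments of Dinur, Kindler, Raz and Safra~\cite{DKRS}, and also appear in recent work on the
shortest vector problem~\cite{SVP}. The difficulty here is quantitative. The statement must hold up to a weight that
exceeds the number of views and nearly equals the size of one table. We achieve this by arranging the lossless expanders
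of Guruswami, Umans and Vadhan~\cite{GUV} in a tree of tensor products. One step uses the transitivity argument of Raz
and Safra~\cite{RazS}.

To turn the torus into a graph we follow~\cite{OAI}. We cut it by many hyperplane arrangements, called charts, and glue
the charts together. The comparison of smoothed gradients across charts, the auxiliary components in the vectors, and the
repair of the triangle inequalities are all adapted from that work. Two changes are needed. First, our hyperplanes are
normal to short lattice vectors instead of Gaussian vectors, and every perturbation of the inner products is a multiple
of one kernel. This preserves the exact orthogonality that $k$ labels require. Second, the Euclidean Poincar\'e
inequality is replaced by hypercontractivity for Cauchy noise. We give complete proofs and use no statement
of~\cite{OAI}.

\paragraph{Organization.} Section~\ref{sec:lattice} builds the lattice and Section~\ref{sec:gap} builds the graph.
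Section~\ref{sec:final} derives the results stated above.

\section{A Lattice with Many Short Vectors}\label{sec:lattice}

Let $X=\F^\ell$. A \emph{view} is a linear space $U$ of linear forms on $X$. Its \emph{labels} are the linear maps
$U\to\F$, and they form a space $\hat U$. A point $x\in X$ has a label $x|_U$, and a label of $U$ restricts to any view
$W\subseteq U$. A \emph{table} on $U$ is a function $T:\hat U\to\Z$. Its \emph{marginal} $T|_W$ sums $T$ over the labels
with a given restriction. We identify $X$ with the labels of the view of all forms.

For a list $\cU$ of views, possibly with repetitions, let $\Omega$ be the disjoint union of the sets $\hat U$. For
$\alpha:X\to\Z$ put $a(\alpha)=(\alpha|_U)_{U\in\cU}\in\Z^\Omega$. We write $a(x)$ when $\alpha$ is the unit mass at $x$.

\begin{theorem}\label{thm:lattice}
For every $\eps\in(0,\frac12]$ there are infinitely many $\ell$ such that, for every $t\in[\ell,\ell^2]$, some list $\cU$
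of at most $\ell^{1+\eps}$ views has the following properties.
\begin{enumerate}
\item[(a)] Every view has between $t$ and $t\ell^\eps$ labels.
\item[(b)] The list splits into at most $\ell^\eps$ classes. Within each class, the labels $x|_U$ of a uniform $x\in X$
are mutually independent.
\item[(c)] If $0<\|\beta\|_1\le t$, then $a(\beta)\ne0$.
\item[(d)] If $\|a(\alpha)\|_1\le t$, then $a(\alpha)=a(\beta)$ for some $\beta$ with $\|\beta\|_1\le t\ell^{\eps-1}$.
\end{enumerate}
Parts (c) and (d) also hold for tables with values in $\Z/2$, where $\|\cdot\|_1$ is the size of the support.
\end{theorem}

The proof is the same for both coefficient groups. In this section implied constants depend on $\eps$, $\ell$ is large,
and
\[
K=t\ell^{\eps/2},\qquad\zeta=10^{-5},\qquad\zeta_0=10^{-4}.
\]

\subsection{Lossless Maps}

Linear maps $A_1,\dots,A_D$ on a common domain are \emph{$(K',\zeta')$-lossless} if
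$\E_i|A_i(B)|\ge(1-\zeta')|B|$ whenever $|B|\le K'$. For nonempty such $B$, Markov's inequality gives
\begin{equation}\label{eq:half}
\Pr_i\big[\,|A_i(B)|\le|B|/2\,\big]\le2\zeta'.
\end{equation}
If $|A_i(B)|>|B|/2$, then some element of $B$ shares its image with no other. So a table with support $B$ has a nonzero
marginal along $A_i$. If moreover $B$ is a subspace or has two elements, then $A_i$ is injective on $B$.

\begin{theorem}[{\cite[Theorem 3.3]{GUV}}]\label{thm:guv}
Let $q,h\ge2$ be powers of two and let $d,m\ge1$. There are $q$ linear maps $\F^d\to\F^{m\log_2q}$ that are
$(h^m,\,dhm/q)$-lossless.
\end{theorem}

The map indexed by $y\in\mathbb F_q$ sends a polynomial $f$ of degree less than $d$ to the values
$(f^{h^i}\bmod E)(y)$ for $0\le i<m$, where $E$ is irreducible of degree $d$. It is $\F$-linear because $h$ is a power of
two, as Cheraghchi~\cite{Che} observed.

\begin{lemma}\label{lem:tensor}
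If the maps $A_i$ are $(K,\zeta')$-lossless, then the maps $A_i\otimes I$ are $(K,2\zeta'\log_2K)$-lossless, for an
identity $I$ of any size.
\end{lemma}
\begin{proof}
Write the elements of $B$ as tuples on which $A_i$ acts entrywise, and form their prefix tree. At each node order the
children so that their numbers of leaves satisfy $w_1\ge w_2\ge\cdots$. Call a child \emph{lost} if its entry has the
same image as that of an earlier sibling. Leaves that lie below no lost child have distinct images.

The first child is never lost. For $j\ge2$, the expected number lost among the first $j$ is at most
$\zeta'j\le2\zeta'(j-1)$. Summing by parts, the lost children of a node have at most $2\zeta'\sum_{j\ge2}w_j$ leaves in
expectation. Each leaf lies below at most $\log_2K$ children that are not first.
\end{proof}

\subsection{Gluing Tables}

\begin{definition}[Frame]
A \emph{frame} in a view $U$ consists of views $U_1,\dots,U_D\subseteq U$ and $U_{ij}=U_{ji}\subseteq U_i\cap U_j$. With
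$U_{ijl}=U_{ij}\cap U_{il}\cap U_{jl}$, we require:
\begin{enumerate}
\item[(F1)] The restrictions $\hat U\to\hat U_i$ are $(K,\zeta_0)$-lossless.
\item[(F2)] For each $i$, the restrictions $\hat U_i\to\hat U_{ijl}$, indexed by $(j,l)$, are $(K,\zeta_0)$-lossless.
\item[(F3)] Suppose that labels $\sigma_j\in\hat U_j$ are given, and $\sigma_j,\sigma_l$ agree on $U_{jl}$ for all but a
$4\zeta_0$ fraction of the pairs $(j,l)$. Then some label of $U$ restricts to $\sigma_j$ for at least $9/10$ of the
indices $j$.
\end{enumerate}
\end{definition}

\begin{lemma}[Gluing]\label{lem:glue}
Let $T_i$ be tables on the views $U_i$ of a frame, with $\|T_i\|_1\le K/3$ and $T_i|_{U_{ij}}=T_j|_{U_{ij}}$ for all
$i,j$. Then there is a table $T$ on $U$ with $T|_{U_i}=T_i$ for all $i$ and $\|T\|_1\le2\E_i\|T_i\|_1$.
\end{lemma}
\begin{proof}
Consider consistent tables, not all zero, whose supports $B_i$ have size at most $K$. We find a label of $U$ such that
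subtracting a signed unit mass at that label lowers $\E_i\|T_i\|_1$ by at least $\frac12$. This suffices: subtraction
preserves consistency, at most $2\E_i\|T_i\|_1\le2K/3$ steps reduce the given tables to zero, and so the supports never
exceed $K$.

Call $\sigma\in B_i$ \emph{clean} for $(j,l)$ if each of $B_i,B_j,B_l$ has exactly one element above
$\sigma|_{U_{ijl}}$. The three tables have the same marginal on $U_{ijl}$. Hence, if $\sigma$ is alone in its fiber, the
other two fibers are nonempty. Let $L_i,L_j,L_l$ be the amounts by which the three supports shrink on restriction to
$U_{ijl}$. Then at most $2L_i+L_j+L_l$ elements of $B_i$ are not clean. By (F2), the average of this over $(i,j,l)$ is at
most $4\zeta_0\E_i|B_i|$. So some $\sigma$ in some $B_i$ is clean for all but a $4\zeta_0$ fraction of the pairs.

For such a pair let $\sigma_j\in B_j$ and $\sigma_l\in B_l$ be the elements above $\sigma|_{U_{ijl}}$. Comparing
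marginals on $U_{ij}$ shows that $\sigma_j$ is the only element of $B_j$ that agrees with $\sigma$ on $U_{ij}$, and that
$T_j(\sigma_j)=T_i(\sigma)$. In particular $\sigma_j$ does not depend on $l$. Comparing marginals on $U_{jl}$ shows that
$\sigma_j$ and $\sigma_l$ agree there. This defines $\sigma_j$ for all but a $4\zeta_0$ fraction of the indices. Choose
the rest arbitrarily and apply (F3). The resulting label $\sigma^*$ has $T_j(\sigma^*|_{U_j})=T_i(\sigma)$ for at least
$3/4$ of the indices. Subtracting $\sign T_i(\sigma)$ at $\sigma^*$ lowers these norms by one and raises the others by at
most one.
\end{proof}

\subsection{Views of Moderate Dimension}

Let $\eta=\eps/100$ and $b=\lceil\log_2K/(1-4\eta)\rceil$, so that $2^b\le t\ell^\eps$. Call a view \emph{small} if its
dimension is at most $b$. We now show how to control a larger view by small ones.

Let $U$ have dimension $d>b$, and put $e=e(U)=\lfloor\eta d\rfloor$. Apply Theorem~\ref{thm:guv} to $\hat U$. Take the
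least powers of two with $h\ge(2d^2/\zeta)^{2/\eta}$ and $q\ge d^2h/\zeta$, and take
$m=\lceil(1-2\eta)d/\log_2h\rceil$. Then $m\log_2q\le d-e$. Appending linear forms to the maps preserves losslessness. So
there are $q=d^{O(1)}$ views $U_j\subset U$ of codimension exactly $e$ whose restrictions are
$(2^{(1-2\eta)d},\zeta)$-lossless. Fix such a choice for every $U$.

For $W\subseteq U$ let $W^\perp\subseteq\hat U$ be the kernel of restriction to $W$. Call $j$ \emph{transversal} to $W$
if $W^\perp\cap U_j^\perp=0$. Put $U_{ij}=U_i\cap U_j$ if $j$ is transversal to $U_i$, and $U_{ij}=0$ otherwise.

\begin{claim}\label{cl:frame}
If $W\subseteq U$ has codimension at most $2e$, then the restrictions from $W$ to $W\cap U_j$ are $(K,\zeta)$-lossless,
and all but a $2\zeta$ fraction of the $j$ are transversal to $W$. The views $U_i,U_{ij}$ form a frame.
\end{claim}
\begin{proof}
A set $B\subseteq\hat W$ of size at most $K$ has a preimage $B'\subseteq\hat U$ of size
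$|B||W^\perp|\le2^{(1-2\eta)d}$. Each label of $W\cap U_j$ has at most $|W^\perp|$ extensions to $U_j$. So the image of
$B$ is at least $1/|W^\perp|$ times as large as the image of $B'$ in $\hat U_j$, which proves losslessness.
Transversality is \eqref{eq:half} applied to $W^\perp$.

Property (F1) is the case $W=U$. Applying the above twice gives (F2) with error $2\zeta$, plus $6\zeta$ for the three
pairs that may fail to be transversal. For (F3), regard $\sigma_j$ as a coset of $U_j^\perp$. For all but a
$12\zeta_0+4\zeta$ fraction of the triples $(i,j,l)$, the three kernels are linearly independent and the three cosets
meet pairwise. Each pair then meets in a single point. The differences of these points lie in the three kernels and sum
to zero, so the points coincide. Now fix the best pair $(i,j)$.
\end{proof}

A \emph{link} is a pair of views $(U,W)$ with $W\subseteq U$ and $|W|\ge K$, in which either $U$ is small or $W$ has
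codimension at least $e(U)$. We define sets $\cL(U)$ and $\cL(U,W)$ of small views recursively. If $U$ is small, they are
$\{U\}$ and $\{U,W\}$. Otherwise $\cL(U)$ is the union of $\cL(U_i,U_{ij})$ over the transversal pairs. Let $W'=W$ if $W$
has codimension at most $2e$. If not, choose $W\subset W'\subset U$ with $W'$ of codimension $e$. Then $\cL(U,W)$ is the
union of
\begin{itemize}
\item $\cL(U)$;
\item $\cL(W',W'\cap U_j)$ and $\cL(U_j,W'\cap U_j)$, for each $j$ transversal to $W'$; and
\item $\cL(W',W)$, if $W'\ne W$.
\end{itemize}
Each pair used here is a link, since its codimension is at least $e$ and $d-3e\ge\log_2K$. Its first member has dimension
at most $d-e$. So the recursion has depth $O(\log d)$, and $\cL(U,W)$ consists of $\exp(O(\log^2d))$ small views inside
$U$, each with at least $K$ labels. It contains $\cL(W)$.

\begin{lemma}\label{lem:link}
There is a constant $C$ such that for every $\alpha:X\to\Z$ one can choose tables $T_U$, depending only on $\alpha$ and
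$U$, with the following property. Let $(U,W)$ be a link with $d=\dim U$ and $3d^Ct\le K$. If
$\|\alpha|_{U'}\|_1\le t$ for all $U'\in\cL(U,W)$, then
\[
\|T_U\|_1\le d^C\max_{U'\in\cL(U)}\|\alpha|_{U'}\|_1,\qquad T_U|_W=T_W,\qquad
T_U|_{U'}=\alpha|_{U'}\ \text{ for all }U'\in\cL(U,W).
\]
\end{lemma}
\begin{proof}
Choose $C$ with $2(1-\eta/2)^C\le1$ and use induction on $d$. For small $U$ take $T_U=\alpha|_U$. Otherwise the tables
$T_{U_i}$ are consistent. For a transversal pair both marginals equal $T_{U_{ij}}$, and on the zero view both equal
$\sum_x\alpha(x)$. Lemma~\ref{lem:glue} gives $T_U$ and the bound on its norm.

The tables $T_U|_{W'}$ and $T_{W'}$ both have marginal $T_{W'\cap U_j}$ for every transversal $j$. Their difference has
support of size at most $K$, so it is zero by Claim~\ref{cl:frame} and \eqref{eq:half}. Hence
$T_U|_W=T_{W'}|_W=T_W$. Finally, every member of $\cL(U,W)$ comes from a link headed by $W'$ or by some $U_j$, so the
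last assertion follows by induction.
\end{proof}

\subsection{Reducing the Number of Views}

Applied directly to $X$, Lemma~\ref{lem:link} would use $\exp(O(\log^2\ell))$ views. We therefore first reduce the
dimension by a more economical method. Let $g=\lceil10/\eps\rceil$, let $\Delta\to\infty$, and put
\[
s=g^{3\Delta},\qquad d_0=s^g,\qquad\ell=s^{g^\Delta}.
\]
Note that $\exp(\Delta^{O(1)})$ and $\exp(O(g^\Delta))$ are both $\ell^{o(1)}$.

\begin{lemma}\label{lem:maps}
There are linear maps $A_1,\dots,A_D:\F^{d_0}\to\F^s$, with $d_0\le D=O(d_0s)$, such that the maps $A_y\otimes I$ are
$(K,\zeta)$-lossless for every identity $I$. The indices split into $O(s^3)$ classes, and the maps of each class are
jointly surjective.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:guv} to $\F^{2d_0}$ with $h=2$, $m=\lceil\log_2K\rceil$, and the least power of two
$q\ge16d_0s/\zeta$. Both $m^2$ and $m\log_2q$ are at most $s$. Let $R_y$ be the space of forms that factor through the
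$y$-th map, so $\dim R_y\le s$. Choose a space of forms $W_0$ that maximizes
\[
\sum_y\dim(R_y\cap W_0)-(qs/d_0)\dim W_0 .
\]
Comparison with the zero space gives $\dim W_0\le d_0$. Restrict the domain to the common kernel of $W_0$. By maximality,
every space $W$ of forms on the new domain meets at most $(qs/d_0)\dim W$ of the restricted spaces $R_y$ nontrivially.

As long as $q/2$ indices are unassigned, we can therefore greedily form a class of $\lfloor d_0/(4s^2)\rfloor$ linearly
independent spaces. Discard the indices that remain at the end. Next restrict the domain to a random subspace of
dimension $d_0$. A nonzero form vanishes on it with probability at most $2^{-d_0}$, and each of the $O(s^3)$ classes
spans at most $2^{d_0/4}$ forms. So for some choice all classes remain independent. Finally enlarge each $R_y$ to
dimension $s$, keeping its class independent.

Discarding indices at most doubles the error, and the other steps do not increase it. By Lemma~\ref{lem:tensor} the final
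error is at most $16d_0m^2/q\le\zeta$.
\end{proof}

\paragraph{The tree.} Take the complete $g$-ary tree of depth $\Delta$. It has $\nu=(g^\Delta-1)/(g-1)$ internal nodes.
Identify $X$ with the tensor product of one copy of $\F^s$ for each leaf. An internal node is \emph{available} if each of
its children currently carries a tensor factor. To \emph{contract} it with index $y\in[D]$ is to apply $A_y$ to the
product of those $g$ factors. This replaces them by one factor $\F^s$ at the node.

A \emph{state} $Y$ records the set of contracted nodes and their indices. Contractions at different available nodes
commute. So a state determines a surjection from $X$, and hence a view $U_Y$ whose labels are the contracted tensors. A
\emph{successor} of $Y$ is obtained by one more contraction. The number of available nodes never increases. Call a state
\emph{final} if this number is less than $r_0=10^5$.

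\begin{claim}\label{cl:tree}
If $Y$ is not final, the views $U_j$ of its successors form a frame in $U_Y$. Here $U_{jl}$ is the view obtained by both
contractions if they are at different nodes, and $U_{jl}=0$ otherwise.
\end{claim}
\begin{proof}
Lemma~\ref{lem:maps} gives (F1), and gives (F2) with error $2\zeta+3/r_0\le\zeta_0$.

For (F3), let $J$ be the set of $j$ for which $\sigma_j$ agrees with at least $9/10$ of all the labels. It omits at most
a $40\zeta_0$ fraction of the indices. Take $j,l\in J$ at different nodes. At least $7/10$ of all indices are at other
nodes and agree with both. So at some third node, at least $7/10$ of the contractions map $\sigma_j|_{U_{jl}}$ and
$\sigma_l|_{U_{jl}}$ to the same tensor. By \eqref{eq:half} the two are equal. Thus all pairs in $J$ agree.

Choose two nodes at each of which $J$ contains at least half of the indices. Stack the corresponding maps into
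$\mathbf A_1$ and $\mathbf A_2$, which are injective by \eqref{eq:half}. Stack the corresponding labels into tensors
$\boldsymbol\sigma_1$ and $\boldsymbol\sigma_2$. Agreement says that
$(I\otimes\mathbf A_2)\boldsymbol\sigma_1=(\mathbf A_1\otimes I)\boldsymbol\sigma_2$. Applying a left inverse of
$\mathbf A_2$ gives $\boldsymbol\sigma_1=(\mathbf A_1\otimes I)\sigma$ for some label $\sigma$ of $U_Y$. If $j\in J$ is
not at the first node, then $\sigma_j$ and $\sigma|_{U_j}$ have the same image under $\mathbf A_1$, so they are equal.
Such $j$ make up at least $1-40\zeta_0-1/r_0$ of all indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Every uncontracted internal node is available or is an ancestor of an available node. So a final state has at most
$r_0\Delta$ uncontracted internal nodes, and its view has dimension between $s$ and $\exp(O(\Delta^2))$. Also, at most
$(\nu+1)^{r_0}=\ell^{o(1)}$ sets of contracted nodes occur in final states.

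The \emph{block} of a final state $Y$ is the union of $\cL(U_Y,U_{Y'})$ over its successors $Y'$. It has
$\exp(O(\Delta^4))=\ell^{o(1)}$ members. Let $\cU$ be the concatenation of all blocks. Then (a) holds, and
$|\cU|\le\ell^{o(1)}D^\nu\le\ell^{1+2/(g-1)+o(1)}\le\ell^{1+\eps}$.

For (b), fix the set of contracted nodes and a class of Lemma~\ref{lem:maps} at each of them. The maps of all the
resulting states are jointly surjective, because their joint map is a composition of surjections. Hence one view from
each of their blocks gives an independent family. This uses $\ell^{o(1)}O(s^3)^\nu\le\ell^\eps$ classes.

For (c), property (F1) and \eqref{eq:half} show that a nonzero table with support of size at most $K$ has a nonzero
marginal on some member of a frame. Follow such marginals to the first final state, and then on to a small view in its
block.

For (d), let $\|a(\alpha)\|_1\le t$. Lemma~\ref{lem:link} gives tables $T_Y$ for the final states. The marginal of $T_Y$
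on a successor $Y'$ is $T_{Y'}$, and its marginals on its block are those of $\alpha$. Extend this to all states by
backward induction, using Claim~\ref{cl:tree} and Lemma~\ref{lem:glue}. Two successors at different nodes are consistent
because they have a common successor. All norms stay below $2^\nu\ell^{o(1)}t\le K/3$. The table $\beta$ of the initial
state then satisfies $a(\beta)=a(\alpha)$.

Moreover $\|\beta\|_1\le2^\nu\E\|T_Y\|_1$, where $Y$ is the first final state reached by uniformly random contractions. A
given $Y$ has probability at most $D^{-(\nu-r_0\Delta)}\le\ell^{-1+o(1)}$. Also $\|T_Y\|_1$ is at most $\ell^{o(1)}$ times
the weight of $a(\alpha)$ on the block of $Y$. Summing over $Y$ gives $\|\beta\|_1\le\ell^{-1+o(1)}t$.
\end{proof}

\section{The Gap Instance}\label{sec:gap}

Fix $\eps,\ell,t,\cU$ as in Theorem~\ref{thm:lattice}, with $\ell$ large. Put $M=|\Omega|$ and $R=t\ell^{\eps-1}$. Then
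$t\le M\le t\ell^{1+2\eps}$.

\begin{theorem}\label{thm:gap}
Let $k\le2^\ell$ be a power of two. There are a weighted graph with $2^M\le|V|\le M^{O(M)}$, a probability measure $\mu$
on $V$, a group $Z$ of order $k$ that acts freely on $V$ and preserves $w$ and $\mu$, and unit vectors $\bar v$, such
that:
\begin{enumerate}
\item If $\mu(S)\le2^{-5R}$, then $\delta(S)\ge\Gamma\mu(S)$, where $\Gamma=\Omega\big(t/(\ell^\eps\log^3M)\big)$.
\item The vectors and the origin satisfy the triangle inequalities, and
$\sum_{z\in Z}\ip{\bar v}{\overline{v'+z}}\le1$ for all $v,v'$.
\item $\sum w(v,v')\|\bar v-\bar v'\|^2=O(\log^2M)$, and no edge joins two vertices of one orbit.
\end{enumerate}
\end{theorem}

\subsection{The Graph}

Let $\T=(\R/\Z)^\Omega$, let $\Lambda\subseteq\Z^\Omega$ be the lattice generated by the vectors $a(x)$, and let
$\Lambda^\perp\subseteq\T$ be its annihilator. A \emph{random normal} is $u=a(x)-a(x')\in\{0,\pm1\}^\Omega$, with $x,x'$
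independent and uniform. Put $N=M^6$, $r=M^{-4}$ and $\tau=M^{-20}/2$. For $\alpha\in\R/\Z$ let $|\alpha|$ be its distance
to $0$, and define
\[
h(\alpha)=\sum_{j\le M^4,\ j\text{ odd}}\frac8{\pi^2j^2}\cos2\pi j\alpha,\qquad\kappa(\theta)=\E_u\,h(\ip u\theta).
\]
The complete series equals $1-4|\alpha|$, so $h$ is within $r$ of that function. Also $|h|\le1$, $|h'|=O(\log M)$ and
$|h''|=O(M^4)$.

\begin{lemma}\label{lem:charts}
There are normals $u_{c,i}$, for $c\in[M^2]$ and $i\in[N]$, with the following properties. We call $c$ a \emph{chart}.
\begin{enumerate}
\item[(i)] No normal is zero, parallel to another, or parallel to a coordinate axis.
\item[(ii)] Each function $\kappa_c(\theta)=\frac1N\sum_ih(\ip{u_{c,i}}\theta)$ satisfies
$\|\nabla\kappa_c-\nabla\kappa\|_\infty\le M^{-2}$ everywhere.
\item[(iii)] Let $J\in\R^\Omega$ have both $\|J\|_\infty$ and $\|J\|_2^2$ at most $\log^2M/t$. Then at least half of the
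charts satisfy $\max_i|\ip{u_{c,i}}J|\le\lambda$, where $\lambda=\Theta(\ell^\eps\log^3M/t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the normals independently at random. Each property holds with probability $1-o(1)$.

The $2M^8$ sampled points of $X$ are distinct with high probability. Then (i) follows from
Theorem~\ref{thm:lattice}(c) and the fact that the entries of a normal sum to zero.

For (ii), Hoeffding's inequality bounds the probability of a deviation $M^{-2}/2$, at one point and in one coordinate, by
$\exp(-\Omega(M^2/\log^2M))$. It suffices to consider a grid of spacing $M^{-8}$, which has $M^{8M}$ points.

For (iii), fix $J$. The contribution of one class of views to $\ip uJ$ is a sum of independent symmetric terms, each at
most $2\|J\|_\infty$. Its variance is at most $2\|J\|_2^2/t$, because every view has at least $t$ equally likely labels.
By Bernstein's inequality it is $O(\log^3M/t)$ except with probability $M^{-10}$. Summing over the classes, a chart fails
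with probability at most $M^{-3}$. So half of the charts fail with probability at most $2^{-M^2}$. Take a union bound
over an $\ell_\infty$-net of the admissible $J$, of radius $M^{-2}$ and size $M^{O(M)}$. Passing to the net changes
$\ip uJ$ by at most $1/t$.
\end{proof}

\paragraph{Vertices.} For $\theta\in\T$ let $v_c(\theta)=(c,p,y)$. Here $p_\omega$ is $\theta_\omega$ and $y_i$ is
$\ip{u_{c,i}}\theta$, each rounded down to a multiple of $\tau$ modulo $1$. Let $\mu$ be the law of $v_c(\theta)$ for
uniform $c$ and $\theta$, and let $V$ be its support. In each chart, $v_c$ is constant on the cells of an arrangement of
$M^{O(1)}$ hyperplanes in $[0,1]^M$. Hence $2^M\le|V|\le M^{O(M)}$.

\paragraph{Edges.} By Lemma~\ref{lem:charts}(i), crossing a facet of a cell changes exactly one entry of $(p,y)$, and
changes it by $\tau$. There are three kinds of edges, and loops are discarded.
\begin{itemize}
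\item A facet of area $A$ at which $y_i$ changes joins its two sides with weight $M^{-2}A/\|u_{c,i}\|_2$.
\item A facet of area $A$ at which $p_\omega$ changes joins its two sides with weight $M^{-2}\cdot MA$.
\item \emph{Gluing edges} have total weight $M^4$. They are distributed as the pair $v_c(\theta),v_{c'}(\theta+z)$, where
$c,c',\theta$ and $z\in\Lambda^\perp$ are independent and uniform.
\end{itemize}

\paragraph{The group.} By Theorem~\ref{thm:lattice}(c) the views span all linear forms on $X$. Choose $\log_2k$
independent forms, each lying in some view $U$. To each form associate the point of $\{0,\frac12\}^\Omega$ that equals
$\frac12$ exactly at the labels of $U$ on which the form is $1$. These points generate $Z$. Since $1/\tau$ is even,
translation by $Z$ permutes the vertices freely and preserves $w$ and $\mu$. For $0\ne z\in Z$, the value $\ip uz$ is
uniform on $\{0,\frac12\}$. As $h(\frac12)=-h(0)$, we obtain
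\begin{equation}\label{eq:zero}
\kappa(z)=0\qquad\text{for }0\ne z\in Z .
\end{equation}

\subsection{Small Sets Expand}

Let $\xi\in[-\frac12,\frac12)^\Omega$ have independent coordinates, each a Cauchy variable of scale $1/(\pi t)$ reduced
modulo $1$. Then $\E e^{2\pi i\ip T\xi}=e^{-2\|T\|_1/t}$ for $T\in\Z^\Omega$. Also $\E|\xi_\omega|=O(\log t/t)$ and
$\E\xi_\omega^2=O(1/t)$. In this subsection $z$ is uniform in $\Lambda^\perp$.

\begin{lemma}\label{lem:hyper}
If $F:\T\to[0,1]$ has mean $m\le2^{-5R}$, then $\E[F(\theta)F(\theta+z+\xi)]\le m/2$.
\end{lemma}
\begin{proof}
Let $F_0$ be the part of the Fourier series of $F$ with frequencies $T\in\Lambda$ satisfying $\|T\|_1\le t$. The
expectation equals
\[
\sum_{T\in\Lambda}e^{-2\|T\|_1/t}|\hat F(T)|^2\le e^{-2}m+\|F_0\|_2^2 .
\]
By Theorem~\ref{thm:lattice}(d), each frequency $T$ of $F_0$ is $a(\beta_T)$ with $\|\beta_T\|_1\le R$. Since $4R\le t$,
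part (c) shows that $T_1+T_2=T_3+T_4$ exactly when $\beta_{T_1}+\beta_{T_2}=\beta_{T_3}+\beta_{T_4}$. Replacing each $T$
by $\beta_T$ therefore gives a function on $(\R/\Z)^X$ with the same $L^2$ and $L^4$ norms as $F_0$.

On the circle, the Poisson operator with multiplier $3^{-|j|/2}$ is a contraction from $L^2$ to $L^4$~\cite{Wei}, and
this property passes to tensor powers. Hence $\|F_0\|_4\le3^{R/2}\|F_0\|_2$. H\"older's inequality gives
$\|F_0\|_2^2=\ip{F_0}F\le3^{R/2}\|F_0\|_2\,m^{3/4}$. So $\|F_0\|_2^2\le3^Rm^{3/2}\le m/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}, part 1]
Let $F_c(\theta)$ indicate that $v_c(\theta)\in S$, and let $F=\E_cF_c$. By the divergence theorem, the distributional
gradient of $F_c$ has the form
\[
\nabla F_c=\sum_i\nu_{c,i}\,u_{c,i}+\sum_\omega\nu'_{c,\omega}\,e_\omega ,
\]
where the signed measures $\nu_{c,i},\nu'_{c,\omega}$ are carried by the cut facets. Using total variation norms, put
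\[
A=\E_c\sum_i\|\nu_{c,i}\|,\qquad B=\E_c\sum_\omega\|\nu'_{c,\omega}\|,\qquad
C=\Pr[F_c(\theta)\ne F_{c'}(\theta+z)].
\]
The edge weights were chosen so that $\delta(S)=A+MB+M^4C$. The triangle inequality gives $\E_c\|F_c-F\|_1\le2C$.

Let $\varphi$ be a smooth product probability density on $[-M^{-2},M^{-2}]^\Omega$ with
$\|\partial_\omega\varphi\|_1=O(M^2)$. Put $G_c=F_c*\varphi$ and $G=F*\varphi$. Since $\|u_{c,i}\|_1\le M$,
\begin{equation}\label{eq:smooth}
\|F-G\|_1\le(A+B)/M,\qquad\E_c\int\|\nabla G-\nabla G_c\|_1=O(M^3C).
\end{equation}
Lemma~\ref{lem:hyper} and the triangle inequality now give
\begin{equation}\label{eq:chain}
\mu(S)\le\Pr[F_c(\theta)\ne F_{c'}(\theta+z+\xi)]\le5C+2\|F-G\|_1+\int\E_\xi|\ip{\nabla G(\theta)}\xi|\,d\theta .
\end{equation}

Fix $\theta$ and let $J=\E_\xi[\xi\,\sign\ip{\nabla G(\theta)}\xi]$, so that the integrand is $\ip{\nabla G(\theta)}J$.
We have $\|J\|_\infty\le\E|\xi_\omega|$, and $\|J\|_2^2\le\E\xi_\omega^2$ by Bessel's inequality. So
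Lemma~\ref{lem:charts}(iii) applies. For at least half of the charts $c$, the following holds at $\theta$:
\[
\ip{\nabla G}J\le\lambda\sum_i|\nu_{c,i}*\varphi|+\sum_\omega|\nu'_{c,\omega}*\varphi|+\|\nabla G-\nabla G_c\|_1 .
\]
The left side is therefore at most twice the average of the right side over all charts. Integrate over $\theta$ and use
\eqref{eq:smooth} and \eqref{eq:chain}. Since $\lambda\ge1/M$, we obtain
$\mu(S)=O(\lambda A+B+M^3C)=O(\lambda\,\delta(S))$.
\end{proof}

\subsection{The SDP Solution}

For vertices $v=(c,p,y)$ and $v'=(c,p',y')$ in the same chart, define
\[
\dist(v,v')=\frac1N\sum_i|y_i-y_i'|+M^{-2}\sum_\omega|p_\omega-p'_\omega| .
\]
Vertices in different charts are at distance $\infty$.

\begin{lemma}\label{lem:Q0}
There is a Gram matrix $Q_0$ of unit vectors indexed by $V$ with the following properties.
\begin{enumerate}
\item[(i)] $Q_0(v,v')=\kappa(p-p')^2+O(r)$, and $Q_0(v,v')=0$ whenever $\kappa(p-p')=0$.
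\item[(ii)] If $\dist(v_1,v_2)\le r$, then $|Q_0(v_1,v')-Q_0(v_2,v')|=O(\log M)\dist(v_1,v_2)$ for every $v'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Fourier coefficients of $h$ are nonnegative. So $h(\alpha-\alpha')=\ip{f(\alpha)}{f(\alpha')}$ for a vector $f$ of
weighted sines and cosines, with $\|f\|\le1$ and $\|f'\|=O(M^2)$. Let $\psi(p)$ be the function $u\mapsto f(\ip up)$, as an
element of $L^2$ of the random normal. For $v=(c,p,y)$ put
\[
\phi_c(p)=N^{-1/2}\big(f(\ip{u_{c,i}}p)\big)_i,\qquad D_v=N^{-1/2}\big(f(y_i)\big)_i-\phi_c(p),
\]
and, with $b$ ranging over the charts,
\[
P_v=\psi(p)\otimes\Big(\psi(p)\oplus\bigoplus_b\big(M^{-7/2}\phi_b(p)+2M^{7/2}\mathbf 1_{b=c}D_v\big)\Big).
\]
For $v'=(c',p',y')$, with all kernels evaluated at $p-p'$, we have
\begin{equation}\label{eq:P}
\ip{P_v}{P_{v'}}=\kappa\cdot\Big[\kappa+2\ip{D_v}{\phi_c(p')}+M^{-7}\sum_b\kappa_b+2\ip{\phi_{c'}(p)}{D_{v'}}
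+4M^7\mathbf 1_{c=c'}\ip{D_v}{D_{v'}}\Big].
\end{equation}

Treat $p$ and $y$ as independent real variables in the convex region $\max_i|y_i-\ip{u_{c,i}}p|\le(M+1)\tau$. This region
contains a lift of every vertex of the chart. In it, each block of $\sqrt N D_v$ has norm $O(M^{-17})$. So the last three
terms in the bracket are $O(M^{-5})$, their derivatives in $p_\omega$ are $O(M^{-4})$, and their derivatives in $y_i$ are
$O(1/N)$. The second term is $O(M^{-17})$, and it equals
\[
\frac2N\sum_ih\big(y_i-\ip{u_{c,i}}{p'}\big)-2\kappa_c(p-p').
\]
Thus \eqref{eq:P} equals $\kappa^2+O(r)$, and its derivative in $y_i$ is $O(\log M/N)$. Its derivative in $p_\omega$ is
$2\kappa\,(\partial_\omega\kappa-\partial_\omega\kappa_c)+O(M^{-4})$, which is $O(M^{-2})$ by Lemma~\ref{lem:charts}(ii).

If $\dist(v_1,v_2)\le r$, then the $p$-parts of $v_1,v_2$ are within $M^{-2}$ in $\ell_1$. Hence the two vertices have
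lifts in the region whose coordinate differences equal their distances on the circle. Integrating along the segment
between the lifts gives (ii) for the vectors $P_v$. It follows that $\|P_v\|^2$ obeys a Lipschitz bound of the same
order. Since $\|P_v\|^2=1+O(r)$, normalizing the vectors preserves (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}, parts 2 and 3]
For a symmetric matrix $Q$ with unit diagonal, define the \emph{slack} of a triple to be
$1-Q(v_0,v_1)-Q(v_0,v_2)+Q(v_1,v_2)$. The triangle inequalities say that all slacks are nonnegative. This holds whenever
$Q$ is the matrix of second moments of random signs.

The function $\E_u(1-4|\ip u{p-p'}|)$ is such a matrix: take the sign that records whether $\ip up$ lies in a uniformly
random half-circle. So is its square, by multiplying two independent copies. Hence the slacks of $Q_0$ are at least
$-O(r)$. Combining this with Lemma~\ref{lem:Q0}(ii), they are at least $-C_1d\log M$ for a constant $C_1$, where
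$d=\min\{r,\dist(v_0,v_1),\dist(v_0,v_2)\}$.

\emph{Repairing the slacks.} For $0<l\le r$ form a random partition of $V$ as follows. Separate the charts. Cut each
coordinate $y_i$ by a Poisson number of random half-circles with mean $1/(2Nl)$, and each $p_\omega$ by a Poisson number
with mean $1/(2M^2l)$. Cut each $p_\omega$ by one further random half-circle. Let $H_l(v,v')$ be the probability that $v$
and $v'$ stay together. This is a Gram matrix of unit vectors with nonnegative slacks, and
\[
1-3\dist(v,v')/l\ \le\ H_l(v,v')\ \le\ e^{-\dist(v,v')/l}.
\]
The further half-circles ensure that $H_l(v,v+z)=0$ for $0\ne z\in Z$. For $l\le d/2$, the slack of $H_l$ is at least
$1-2e^{-2}\ge\frac12$. So $H=\frac1r\int_0^rH_l\,dl$ has slack at least $d/(4r)$. Put
\[
Q=\frac{Q_0+\vartheta H}{1+\vartheta},\qquad\vartheta=4C_1r\log M .
\]
Then $Q$ has nonnegative slacks, and its entries are at least $-O(r)\ge-\frac13$.

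\emph{Feasibility.} Let $q_v$ be unit vectors with Gram matrix $Q$, and set $\bar v=q_v\otimes q_v$. For any triple, the
three slacks and the number $1+Q(v_0,v_1)+Q(v_0,v_2)+Q(v_1,v_2)$ are nonnegative. Divided by $4$, they are the
probabilities of the four sign patterns, up to a global sign, in a distribution with second moments $Q$. Multiplying two
independent copies shows that the vectors $\bar v$ satisfy the triangle inequalities. Those involving the origin hold
because $0\le\ip{\bar v}{\bar v'}\le1$. By \eqref{eq:zero}, the vectors $q_{v'+z}$ for $z\in Z$ are orthonormal. Bessel's
inequality gives $\sum_z\ip{\bar v}{\overline{v'+z}}=\sum_zQ(v,v'+z)^2\le1$.

\emph{Cost.} We have $\|\bar v-\bar v'\|^2\le4(1-Q(v,v'))$. Across a facet, $\dist(v,v')$ is $\tau/N$ or $\tau/M^2$.
Lemma~\ref{lem:Q0}(ii) and the lower bound on $H_l$ then give $1-Q(v,v')=O(\log^2M)\dist(v,v')$. The facets at which $y_i$
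changes have total area $\|u_{c,i}\|_2/\tau$, and those at which $p_\omega$ changes have total area $1/\tau$. So the first
two kinds of edges cost $O(\log^2M)$ in total.

On a gluing edge, $p-p'$ is within $\tau$ of a point of $\Lambda^\perp$ in $\ell_\infty$. So $\kappa(p-p')=1-O(r)$ and
$1-Q(v,v')=O(r\log M)$, and these edges cost $O(\log M)$ in total. Every edge has length $o(1)$, so none joins two
vertices of one orbit.
\end{proof}

\section{Proofs of the Main Results}\label{sec:final}

Fix $\gamma$ and $\eps$, and put $\gamma'=2\gamma/(1-\gamma)\in(0,1]$. Apply Theorems~\ref{thm:lattice}
and~\ref{thm:gap} with a sufficiently small $\eps'$ in place of $\eps$, and with
\[
t=\ell^{1+\gamma'-2\eps'},\qquad\log_2k=\lfloor\ell^{\gamma'}\rfloor,\qquad\rho=1/k .
\]
Then $R=\ell^{\gamma'-\eps'}$, so $2\rho^\eps\le2^{-5R}$ for large $\ell$. The views span all linear forms, so there are
$\Omega(\ell/\log\ell)$ of them. Hence
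\begin{equation}\label{eq:params}
\log|V|=\ell^{2+\gamma'\pm O(\eps')},\qquad\frac\Gamma{\log^2M}\ge\ell^{1+\gamma'-O(\eps')}
=\big(\log|V|\log k\big)^{1/2-O(\eps')} .
\end{equation}
Since $\gamma'/(2+\gamma')=\gamma$, the number $\log k$ lies in the required range.

\begin{proof}[Proof of Theorem~\ref{thm:ug}]
The vertices of the game are the orbits of $Z$, and the labels of an orbit are its $k$ elements. Each orbit of edges is a
perfect matching between two vertex orbits. It becomes one constraint, with the common weight of its edges.

A labeling is a set $S$ with $\mu(S)=1/k$. A violated constraint contributes two edges to the cut, and a satisfied one
contributes none. So every labeling costs $\delta(S)/2\ge\Gamma/(2k)$. The vectors $\bar v/\sqrt k$ are feasible and cost
$O(\log^2M/k)$. The game has $|V|/k$ vertices, so \eqref{eq:params} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sse} and Corollary~\ref{cor:part}]
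It remains to replace $\mu$ by cardinality. Let $L=\lceil\Gamma|V|\rceil$. Add weight $\Gamma(\mu(v)+\mu(v'))/L$ to every
pair $v\ne v'$. The added weight totals at most $1$. Every $S$ with $\mu(S)\le2\rho^\eps$ now satisfies
\[
\delta(S)\ge\Gamma\mu(S)+\frac{\Gamma|S|}{2L}\ge\frac\Gamma{2L}\sum_{v\in S}\lceil L\mu(v)\rceil .
\]
Replace each $v$ by $\lceil L\mu(v)\rceil$ copies. One copy keeps the edges of $v$, and all copies are joined to one
another by edges of weight $\Gamma$. The new graph has $L\le n\le2L$ vertices. A set that separates two copies has
boundary at least $\Gamma$. Any other set of at most $\rho^\eps n$ vertices comes from a set of measure at most
$2\rho^\eps$. In both cases its expansion is at least $\Gamma/(2n)$.

Give every copy of $v$ the vector $\bar v$. The number of copies is constant on each orbit, so part 2 of
Theorem~\ref{thm:gap} gives $\sum_v\ip{\bar u}{\bar v}\le n/k$. The total cost is still $O(\log^2M)$, and hence
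$\mathrm{SDP}_\rho=O(\log^2M/n)$. Theorem~\ref{thm:sse} follows from \eqref{eq:params}. The spreading condition of the
corollary holds because all inner products are nonnegative. Its lower bound follows by summing the expansion bound over
the parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Use Theorem~\ref{thm:lattice} over $\Z/2$ with a small $\eps'\le\eps/4$ and $t=\ell^{2-2\eps'}$. Then $M\le\ell^3$ and
$R=\ell^{1-\eps'}$. Put $k=2^\ell$, and let $\mathcal C\subseteq\F^\Omega$ be the span of the vectors $a(x)$. Consider the
walk on $\F^\Omega$ that adds a uniform element of $\mathcal C^\perp$ and then flips each coordinate independently with
probability $p$, where $1-2p=\exp(-\ell^{\eps'}/t)$.

The character $T$ has eigenvalue $(1-2p)^{\|T\|_1}$ if $T\in\mathcal C$, and $0$ otherwise. The $k$ distinct characters
$a(x)$ have weight at most $\ell^{1+\eps'}$, so their eigenvalues are at least $1-\ell^{4\eps'-1}$. Now repeat the proof
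of Lemma~\ref{lem:hyper}, using Bonami's inequality $\|F_0\|_4\le3^{R/2}\|F_0\|_2$ for polynomials of degree $R$ on the
Boolean cube~\cite{Bon}. It shows that one step from a uniform point of a set of measure $m$ stays in the set with
probability at most $\exp(-\ell^{\eps'})+3^R\sqrt m$. This is $o(1)$ for $m\le k^{-\eps}$.
\end{proof}

\end{document}
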